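\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\QSt}{\operatorname{QSt}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{The Conley conjecture for del Pezzo surfaces from infinitesimal gradings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Hamiltonian diffeomorphism of a monotone del Pezzo surface of degree at most four has infinitely many periodic points. The quantum cohomology of such a surface has a summand with a hidden fractional grading, of Calabi--Yau dimension $1$, $\frac43$, $\frac32$ or $\frac53$. Using quantum Steenrod operations, we show that its weights bound the mean indices of fixed points, as the integer grading does on a Calabi--Yau manifold. Among positive monotone four-manifolds, the Conley conjecture now remains undecided only for the quintic del Pezzo surface.
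\end{abstract}

\section{Introduction}

A closed symplectic manifold satisfies the \emph{Conley conjecture} if each of its Hamiltonian diffeomorphisms has infinitely many periodic points. Following Salamon--Zehnder \cite{SZ} and Hingston \cite{Hin}, this was proved for aspherical manifolds \cite{Gin}, for Calabi--Yau manifolds \cite{GG09,Hein}, and for negative monotone manifolds \cite{CGG13}. More generally, it holds unless both $\omega$ and $c_1$ are positive on some sphere \cite{GG19}.

On a positive monotone manifold, however, the conjecture can fail: a generic element of the torus acting on a toric manifold has finitely many periodic points. All known counterexamples carry Hamiltonian circle actions, and it is an open problem whether the conjecture holds in their absence \cite{GG15}. The index arguments of the Calabi--Yau case break down, because recapping an orbit changes its index. To our knowledge, the conjecture has not been established for any simply connected positive monotone manifold of positive dimension.

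We establish it for four such manifolds. Write $X_d$ for the del Pezzo surface of degree $d$, with a symplectic form in the class $c_1$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
For $d\leq4$, every Hamiltonian diffeomorphism of $X_d$ has infinitely many periodic points.
\end{thm}

No nondegeneracy is assumed. A closed symplectic four-manifold with $[\omega]=c_1$ is a del Pezzo surface \cite{OO}, and those of degree at least six are toric. This gives the following consequence.

\begin{corollary}
A closed symplectic four-manifold with $[\omega]=c_1$ and $b_2\neq5$ satisfies the Conley conjecture if and only if it is not toric.
\end{corollary}

The excluded manifold is $X_5$, for which our argument does not give an answer.

The idea comes from Kim's theory of infinitesimal gradings \cite{Kim}. A $\Z/2$-graded summand of a monotone theory can have weights, possibly fractional, which are computable from quantum cohomology and can replace the missing integer grading. Kim uses them to carry the Seidel--Thomas faithfulness argument from graded to monotone Fukaya categories. We use them to do the same for the Salamon--Zehnder index argument. We now describe the three steps.

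\subsection{Infinitesimal weights}

For $d=4,3,2,1$, set $\theta=\frac12,\frac13,\frac14,\frac16$ respectively. Quantum multiplication by $c_1$ on $X_d$ has a multiple eigenvalue. Its eigenspace has codimension two, and is spanned by the primitive lattice $R=c_1^\perp$ and a class $\sigma$. Kim's closed-string grading is defined when $c_1$ acts as a scalar on the generalized eigenspace. Here it has a Jordan block, so we read the weights from flat sections of the quantum connection. The classes in $R$ have weight $1$, and $\sigma$ has weight $2-\theta$. Twice the distance of the latter from the middle weight is $2-2\theta$, the infinitesimal Calabi--Yau dimension of the summand.

These weights appear as orders of vanishing of quantum Steenrod operations.

\begin{thm}[Theorem \ref{thm:steenrod}]
Let $p\equiv1\pmod{12}$. There is a polynomial $y$ in $q/t$ with constant term $1$ such that, for $\alpha\in R$,
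\[
\QSt(\alpha)=-y\,t^{p-1}\alpha,\qquad
\QSt(\sigma)=y\,t^{(p-1)(2-\theta)}\bigl(u\,q^{(p-1)\theta}\sigma+O(t)\bigr),\quad u\in\F_p^\times.
\]
\end{thm}

\subsection{Weights and mean indices}

Suppose that $\varphi$ has finitely many periodic points. Shelukhin's theorem on the Hofer--Zehnder conjecture \cite{She22} does not apply directly, since $QH^*(X_d)$ is not semisimple. It does apply after a generic twist of the coefficients, and shows that no iterate of $\varphi$ has a Floer differential. After normalization, the spectral invariant $c_k(a)\in[0,2]$ of a class $a$ under $\varphi^k$ is then half the mean index of an orbit. We show that it is bounded below by the weight.

\begin{thm}[Theorem \ref{thm:weight}]
In this situation, for every $k\neq0$, we have $c_k(a)\geq1$ for all nonzero $a\in R\oplus\langle\sigma\rangle$, and $c_k(\sigma)\geq2-\theta$.
\end{thm}

The factor $y$ is a unit for the action filtration, and it is essential to divide by it. The order of vanishing alone would give a bound weaker by $\theta$.

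\subsection{Periodic points}

The first inequality leaves at most four Floer generators whose mean index varies under iteration. The second says that, at every iterate, one of them has mean index at most $1$. We show that each does so for at most a quarter of the iterates, and that they cannot take turns exactly.

The comparison of Steenrod operations with spectral invariants is due to Shelukhin \cite{She21} and \c Cineli--Ginzburg--G\"urel \cite{CGG22}. They proved that a pseudo-rotation forces a quantum correction to $\QSt(\pt)$. Seidel--Wilkins \cite{SW} found no such correction for the cubic surface modulo $2$, and deduced that it has no pseudo-rotation. For $d=3$, their observation and Proposition \ref{prop:perfect} give a second route to Theorem \ref{thm:intro}. Our inequality applies when the correction is present, and we need both of its parts for $d=4$. Twisting the coefficients to reach semisimplicity is an idea used by Bai--Xu \cite{BX} for toric manifolds. The relation between Steenrod operations and exponents of the quantum connection also appears in Chen's work \cite{Chen}.

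\subsection{Organization of the paper}

Section 2 computes the weights and the Steenrod operations. Section 3 states the results we use from Floer theory and proves the weight inequality. Section 4 proves Theorem \ref{thm:intro}. The appendix treats quantum cohomology with generic coefficients.

\section{Algebra of infinitesimal weights}

Throughout, $X=X_d$ with $d\leq4$, and $h=c_1(X)=[\omega]$. The variable $q$ has degree $2$ and records the Chern number.

\subsection{Quantum cohomology}

Let $N_i$ be the sum of the genus-zero Gromov--Witten invariants of Chern number $i$ through $i-1$ points \cite{GP}. We list these together with three constants satisfying $M=C\theta(1-\theta)$.
\[
\begin{array}{c|ccc|ccc}
d&N_1&N_2&N_3&M&C&\theta\\ \hline
4&16&10&16&4&16&1/2\\
3&27&27&84&6&27&1/3\\
2&56&138&1248&12&64&1/4\\
1&252&5130&446400&60&432&1/6
\end{array}
\]
Over $\Z[1/6]$ we have $H^*(X)=\langle1,h,\pt\rangle\oplus R$, where $R=h^\perp\subset H^2(X)$ has rank $9-d$. The quantum product is invariant under the Weyl group of type $D_5,E_6,E_7$ or $E_8$, which acts irreducibly on $R$. The divisor axiom gives
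\begin{equation}\label{eq:products}
h*h=d\,\pt+\tfrac{N_1}{d}qh+4N_2q^2,\qquad
h*\pt=\tfrac{4N_2}{d}q^2h+3N_3q^3,\qquad
h*\alpha=-Mq\alpha
\end{equation}
for $\alpha\in R$. The last scalar is found by taking the trace over $R$. Set
\[
T=h+Mq,\qquad \sigma=T*(T-Cq)=d\,\pt-Mqh-\tfrac12M^2q^2.
\]
Then \eqref{eq:products} gives $T^3=CqT^2$ and $T*R=0$. Hence $\ker T=R\oplus\langle\sigma\rangle$, which has codimension two. For $\alpha,\beta\in R$, the product $\alpha*\beta$ lies in $\ker T$. Its component in $R$ vanishes, since these Weyl groups have no invariant cubic form. Thus
\begin{equation}\label{eq:primitive}
\alpha*\beta=\frac{\alpha\cdot\beta}{d}\,\sigma,\qquad \alpha*\sigma=0.
\end{equation}
In particular $\sigma$ spans an ideal, and
\[
\chi(a)=\frac1d\int_X\sigma*a
\]
is a ring homomorphism, characterized by $a*\sigma=\chi(a)\sigma$.

\subsection{Flat sections and weights}

Let $t$ have degree $2$, and put $x=q/t$ and $\delta=tq\partial_q$. We use the quantum connection shifted by the multiple eigenvalue,
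\[
D=\delta+T*{}.
\]
We have $D1=T$ and $D^21=T^2+tMq$. From \eqref{eq:products} we get $q\partial_q(T^2)=(C-M)qT+MCq^2$. These identities give the hypergeometric equation of \cite{Giv}:
\begin{equation}\label{eq:L}
L1=0,\qquad L=D^3-Cq(D+\theta t)\bigl(D+(1-\theta)t\bigr).
\end{equation}
Also $D(f\alpha)=(\delta f)\alpha$ for $\alpha\in R$ and any scalar function $f$.

For a class $a$ in quantum cohomology at $q=1$, let $\hat a$ be its homogeneous lift of degree zero.

\begin{defn}
A rational class $a\in\ker T$ \emph{has weight} $w$ if $D$ annihilates a homogeneous formal series $x^w(\hat a+O(t))$.
\end{defn}

The term of order $t$ in this equation says that $\mathrm{gr}_X(a)\equiv2wa$ modulo the image of $T$, where $\mathrm{gr}_X$ is the degree operator. If $T$ vanished on the summand, with idempotent $\pi$, then $2w$ would be an eigenvalue of the operator $\pi*\mathrm{gr}_X$ of \cite{Kim}. Classes in $R$ are flat and have weight $1$.

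\begin{lemma}\label{lem:flat}
If $z$ is a scalar solution of $\delta^3z+Cq(\delta+\theta t)(\delta+(1-\theta)t)z=0$, then
\[
v(z)=z\,D^21-(\delta z+Cqz)\,D1+(\delta^2z+Cq\,\delta z)\,1
\]
satisfies $Dv(z)=0$. If $z=x^m(1+O(x^{-1}))$, then $v(z)=x^m(\sigma+O(t))$.
\end{lemma}
\begin{proof}
Apply $D$ and eliminate $D^31$ using \eqref{eq:L}. The coefficients of $D^21$ and $D1$ vanish identically, and the coefficient of $1$ is the given equation. Each $\delta$ raises the order in $t$, so the leading term is $x^m(T^2-CqT)$.
\end{proof}

Over $\mathbb Q$ there is a formal solution with $m=-\theta$, so $\sigma$ has weight $2-\theta$. We need its counterpart in positive characteristic. Fix a prime $p\equiv1\pmod{12}$, for instance $p=13$, and work over $\F=\F_p$. Put $j=(p-1)\theta$, so that $0<j<p-1$ and $j\equiv-\theta$. Define
\begin{equation}\label{eq:y}
y=\sum_{m=0}^jy_mx^m,\qquad y_0=1,\qquad (m+1)^3y_{m+1}=C(m+\theta)(m+1-\theta)y_m.
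\end{equation}
The factor $(m+\theta)(m+1-\theta)$ first vanishes at $m=j$. Hence $y_j\neq0$, and $L(y\alpha)=0$ for $\alpha\in R$. Likewise $z=y(-x)$ solves the equation in Lemma \ref{lem:flat}. The resulting flat section $v=v(z)$ is polynomial in $q$, and
\begin{equation}\label{eq:v}
v|_{q=0}=d\,\pt,\qquad v=(-1)^jy_j\,x^j\bigl(\sigma+O(t)\bigr).
\end{equation}

\subsection{Quantum Steenrod operations}

Seidel--Wilkins \cite{SW} associate to an even class $b$ an $\F[q,t]$-linear endomorphism $Q\Sigma_b$ of $H^*(X;\F)[q,t]$, of degree $p|b|$. The odd equivariant variable does not occur, for parity reasons. These operations have the following properties.
\begin{enumerate}
\item[(Q1)] They commute with the quantum connection, and hence with $D$.
\item[(Q2)] At $t=0$, $Q\Sigma_b$ is quantum multiplication by $b^p$. At $q=0$ and for $|b|=2$, it is the cup product with $b^p-t^{p-1}b$.
\item[(Q3)] Extend them additively, with $Q\Sigma_{qb}=q^pQ\Sigma_b$. Then $Q\Sigma_bQ\Sigma_{b'}=Q\Sigma_{b*b'}$.
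\end{enumerate}
The quantum Steenrod power is $\QSt(b)=Q\Sigma_b(1)$.

\begin{thm}\label{thm:steenrod}
For $\alpha\in R$, we have $\QSt(\alpha)=-t^{p-1}y\,\alpha$. Moreover, $\QSt(\sigma)=t^{2p-2}y\,v$.
\end{thm}
\begin{proof}
Suppose that $w\in H^*(X;\F)[q,t]$ is killed by $L$ or by $D$, and that its lowest term in $q$ is $q^mw_m$. Then $w_m$ is killed by a power of $tm+h\cup$. Since $h\cup$ is nilpotent, $p$ divides $m$. So if $w$ vanishes at $q=0$, it is divisible by $q^p$.

Put $E=Q\Sigma_\alpha$ and $w=E(1)+t^{p-1}y\alpha$. This class is killed by $L$, by (Q1) and \eqref{eq:L}, and it vanishes at $q=0$ by (Q2). Having degree $2p$, it is a constant multiple of $q^p$. At $t=0$ it equals $\alpha^p$, which is zero by \eqref{eq:primitive}. This proves the first formula.

Next put $w=E(\alpha)+d^{-1}(\alpha\cdot\alpha)t^{p-1}v$. It is flat, has degree $2p+2$, and vanishes at $q=0$. So $w=q^p(\beta+st+s'q)$ with $\beta\in H^2(X;\F)$ and $s,s'\in\F$. At $t=0$ it equals $\alpha^{p+1}=0$, whence $\beta=0$ and $s'=0$. Since $D1\neq0$, flatness gives $s=0$.

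Finally, take $\alpha$ with $\alpha\cdot\alpha\neq0$. By (Q3) and \eqref{eq:primitive},
\[
\frac{\alpha\cdot\alpha}{d}\QSt(\sigma)=E(E(1))=-t^{p-1}y\,E(\alpha)=\frac{\alpha\cdot\alpha}{d}\,t^{2p-2}y\,v.\qedhere
\]
\end{proof}

\section{Geometry}

\subsection{Spectral invariants}

We use the conventions of \cite{GG09}. A quantum cohomology class of degree $2m$ corresponds to Floer homology in index $2-2m$. Recapping by a sphere of Chern number one lowers the action $\mathcal A$ by $1$, and lowers the index and the mean index $\Delta$ by $2$. Thus $\widetilde{\mathcal A}=\mathcal A-\Delta/2$ is independent of the capping, and it is homogeneous under iteration. The spectral invariants satisfy $c(qa,G)=c(a,G)-1$.

Let $H$ generate $\varphi$, and let $H^{(k)}$ generate the $k$th power of the corresponding path, for $k\in\Z$. For a class $a\in QH^*(X;\F)|_{q=1}$, set
\[
c_k(a)=c(\hat a,H^{(k)}).
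\]
We use four standard properties.
\begin{enumerate}
\item[(S1)] The function $c_k$ defines a filtration by subspaces. The number $c_0(a)$ is half the degree of the highest nonzero component of $a$.
\item[(S2)] $c_{k+l}(a*b)\leq c_k(a)+c_l(b)$ \cite{Oh}.
\item[(S3)] $c_{-k}(a)=2-\min\{c_k(b):\int_Xa*b\neq0\}$ \cite{EP}.
\item[(S4)] If $\varphi^k$ has isolated fixed points, $a\in H^2(X;\F)$ and $b\neq0$, then $c_k(a*b)<c_k(b)+1$ \cite[Section 6]{GG09}.
\end{enumerate}
We count the values of $c_k$ with multiplicities given by the dimensions of the graded pieces. There are $12-d$ of them.

An isolated capped orbit $\bar z$ has local Floer homology $HF^{\loc}_*(\bar z)$, supported in $[\Delta(\bar z)-2,\Delta(\bar z)+2]$. Call a Hamiltonian with isolated orbits \emph{perfect} if the dimensions of these groups, summed over the uncapped orbits, add up to $\dim H^*(X)$. In that case the action spectral sequence collapses. Consequently the local groups lie in even degrees, filtered Floer homology injects into total Floer homology, and the graded pieces are sums of local groups.

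\subsection{Perfect iterates}

For the rest of the paper, suppose that $\varphi$ has finitely many periodic points. Replacing it by an iterate, we arrange the following.
\begin{enumerate}
\item[(N1)] Every periodic point is fixed. At a fixed point, $d\varphi$ has no negative eigenvalue, and no eigenvalue which is a root of unity other than $1$.
\item[(N2)] Write all the Krein-positive eigenvalues other than $1$, at all fixed points, as $e^{2\pi i\tau}$. The closed subgroup $\mathbb T$ of a torus generated by the tuple of these \emph{rotation numbers} $\tau$ is connected.
\end{enumerate}
By (N1), the local Floer homology of a fixed point changes only by a shift under positive iteration \cite{GG10}.

A character $\rho:H_2(X;\Z)\to\mathbb K^\times$, with $\mathbb K$ a field containing $\F$, twists quantum and Floer homology by weighting each curve according to its class. It leaves actions and indices unchanged. It also leaves local Floer homology unchanged, apart from extending scalars.

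\begin{thm}[Shelukhin \cite{She22}]\label{thm:HZ}
If the twisted quantum cohomology is semisimple, then a Hamiltonian diffeomorphism with finitely many periodic points is perfect.
\end{thm}

Theorem A of \cite{She22} is stated for $\rho=1$, so we explain why its proof allows the twist. It combines two estimates on the finite bars of the Floer barcode.

The first bounds their lengths uniformly. It uses only semisimplicity and the filtered pair-of-pants product. This product counts curves in prescribed classes, and so is defined with any $\rho$.

The second says that their total length is multiplied by at least $p$ on passing to the $p$th iterate. It comes from the equivariant pair-of-pants product, which is likewise defined with any $\rho$. That product identifies the Tate complexes of the $p$th tensor power and of the $p$th iterate. This identification is checked on local Floer homology, where $\rho$ plays no role. The Tate complex of the tensor power is obtained from the Floer complex by extending scalars along the Frobenius of $\mathbb K$, which preserves bar lengths.

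Thus both estimates hold with the twist. As the number of bars stays bounded under iteration, together they exclude finite bars.

\begin{proposition}\label{prop:perfect}
For all $k\neq0$, the Hamiltonian $H^{(k)}$ is perfect. After adding a constant to $H$, the values of $c_k$ are the numbers $\Delta(\bar z)/2$, where $\bar z$ runs over the capped orbits of $H^{(k)}$, each counted $\dim HF^{\loc}_2(\bar z)$ times. In particular they lie in $[0,2]$.
\end{proposition}
\begin{proof}
Let $\mathbb K$ be the fraction field of $\F[H_2(X;\Z)]$, and let $\rho$ be the tautological character. By Proposition \ref{prop:field}, the twisted quantum cohomology at $q=1$ is a field. Theorem \ref{thm:HZ}, applied to each iterate, proves the first assertion.

Hence the values of $c_k$ are the actions
\begin{equation}\label{eq:action}
k\widetilde{\mathcal A}(z)+\Delta(\bar z)/2,\qquad 0\leq\Delta(\bar z)\leq4,
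\end{equation}
of the indicated orbits, where $z$ is the underlying orbit of $H$. The twisted invariants $c_k^\rho$ have the same values. Every nonzero twisted class $a$ is invertible, so (S1) and (S2) give $|c_k^\rho(a)-c_k^\rho(1)|\leq2$. Letting $k\to\infty$ in \eqref{eq:action}, we find that all fixed points with nonzero local homology have the same $\widetilde{\mathcal A}$. Adding a constant to $H$ makes this number zero.
\end{proof}

\subsection{The weight inequality}

We recall what we need from $\Z/p$-equivariant Floer theory \cite{Sei,SZh,She22}. For a Hamiltonian $G$, the iterate $G^{(p)}$ has a filtered equivariant complex, on which $t$ acts freely and without changing the action. Its quotient by $t$ is the cone of $1-g$ on the ordinary Floer complex, where $g$ generates $\Z/p$. The equivariant PSS isomorphism identifies its even homology with $QH^*(X)[[t]]$, and reduces modulo $t$ to the usual PSS map. Here $q$ is inverted.

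For $A$ outside the action spectrum, let $\mathcal F^A\subset QH^*(X)[[t]]$ be the image of the even homology in action less than $A$. We use two facts.
\begin{enumerate}
\item[(E1)] Each $\mathcal F^A$ is stable under $t$, and $q\mathcal F^A=\mathcal F^{A-1}$. Every element of $QH^*(X)[t]$ lies in some $\mathcal F^A$.
\item[(E2)] If $a$ is homogeneous and $A>p\,c(a,G)$, then $t\QSt(a)\in\mathcal F^A$.
\end{enumerate}
Property (E2) expresses that the equivariant pair-of-pants product respects action and corresponds to $\QSt$ under the PSS maps. See \cite{Wil,She21,CGG22} for $p=2$, and \cite{AS,BSWX} for odd $p$.

\begin{lemma}\label{lem:divide}
Suppose that $G^{(p)}$ is perfect. Let $a$ be homogeneous, and suppose that $\QSt(a)=t^my\,w$, where $w\in QH^*(X)[t]$ has nonzero constant term $b$. Then
\[
c(b,G^{(p)})\leq p\,c(a,G).
\]
\end{lemma}
\begin{proof}
We first claim that $tw'\in\mathcal F^A$ implies $w'\in\mathcal F^A$. Let $\xi$ be a filtered equivariant class mapping to $tw'$. Filtered Floer homology is even and injects into total Floer homology. By the cone description, the reduction of $\xi$ modulo $t$ is therefore determined by its image in total Floer homology, which is zero. Hence $\xi=t\xi'$. The module $QH^*(X)[[t]]$ has no $t$-torsion, so $\xi'$ maps to $w'$.

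Now take $A>p\,c(a,G)$. By (E2) and the claim, $t^jy\,w\in\mathcal F^A$. If $w\in\mathcal F^B$, then
\[
t^jw=t^jy\,w-\sum_{i=1}^jy_iq^it^{j-i}w\in\mathcal F^{\max(A,B-1)}.
\]
By the claim again, $w\in\mathcal F^{\max(A,B-1)}$. Repeating this step gives $w\in\mathcal F^A$. Reducing modulo $t$, we obtain $c(b,G^{(p)})\leq A$.
\end{proof}

\begin{thm}\label{thm:weight}
For every $k\neq0$, we have $c_k(\sigma)\geq2-\theta$, and $c_k(a)\geq1$ for all nonzero $a\in\ker T$.
\end{thm}
\begin{proof}
Apply Lemma \ref{lem:divide} to $G=H^{(k)}$ and the class $\hat\sigma=q^{-2}\sigma$. By Theorem \ref{thm:steenrod} and \eqref{eq:v}, the class $b$ is a nonzero multiple of $q^{-(2p-2-j)}\hat\sigma$. Therefore
\[
c_{pk}(\sigma)+(p-1)(2-\theta)\leq p\,c_k(\sigma).
\]
The infimum $I$ of $c_k(\sigma)$ over $k\neq0$ is finite by Proposition \ref{prop:perfect}. It satisfies $I+(p-1)(2-\theta)\leq pI$, so $I\geq2-\theta$.

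Next let $a=\alpha+s\sigma$, with $0\neq\alpha\in R$ and $s\in\F$. Theorem \ref{thm:steenrod} gives
\[
\QSt(\hat a)=-t^{p-1}y\,\bigl(q^{-p}\alpha-s\,q^{-2p}t^{p-1}v\bigr).
\]
Since $j<p-1$, the second term in the bracket is divisible by $t$. Thus $b=-q^{-(p-1)}\hat\alpha$, and
\[
c_{pk}(\alpha)+(p-1)\leq p\,c_k(a).
\]
Let $I'$ be the infimum of $c_k(a)$ over $k\neq0$ and $0\neq a\in\ker T$. As $2-\theta\geq1$, the two cases together give $I'+(p-1)\leq pI'$. Hence $I'\geq1$.
\end{proof}

\section{Periodic points}

We keep the assumptions of Section 3.2 and derive a contradiction. Write $\{s\}$ for the fractional part of $s$.

\subsection{Mean indices under iteration}

\begin{lemma}\label{lem:types}
There are $12-d$ functions $r:\Z\setminus\{0\}\to[0,2]$ whose values at $k$ are the values of $c_k$. They satisfy $r(-k)=2-r(k)$. For $k>0$, each has one of the following forms, where $\tau,\tau'$ are rotation numbers:
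\begin{enumerate}
\item[(0)] $r(k)=1$;
\item[(I)] $r(k)=\{k\tau\}+\varepsilon$, with $\varepsilon\in\{0,1\}$;
\item[(II)] $r(k)=\{k\tau\}+\{k\tau'\}$, with $\tau+\tau'$ irrational.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition \ref{prop:perfect}, a local Floer class of degree $\mu$ at a capped orbit of mean index $\Delta$ contributes the value
\[
r=1+(\Delta-\mu)/2,
\]
which is independent of the capping. Passing to the inverse changes the signs of $\Delta$ and $\mu$.

For $k>0$, we use the splitting of local Floer homology into a nondegenerate part and a unipotent part \cite{GG10}. An elliptic pair of eigenvalues contributes $2\{k\tau\}-1$ to $\Delta-\mu$. Eigenvalues off the unit circle contribute zero. The unipotent part contributes integers independent of $k$. Thus $r(k)$ is the sum of a constant and at most two terms $\{k\tau\}$. By (N1) we have $\Delta\equiv2k\sum\tau\pmod2$, and $\mu$ is even, so the constant is an integer.

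With two elliptic pairs the constant is zero. By (N2), the sum $\tau+\tau'$ is irrational or an integer, and in the latter case $r=1$. With one elliptic pair we obtain (I), since $0\leq r\leq2$.

With no elliptic pair, $r\in\{0,1,2\}$. If $r=0$, there is a capped orbit with $\Delta=0$ and $HF^{\loc}_2\neq0$. This is a symplectically degenerate maximum, and it forces infinitely many periodic points by \cite[Theorem 1.18]{GG09}. The case $r=2$ is the same for $\varphi^{-1}$.
\end{proof}

Call the functions of types (I) and (II) \emph{moving}. They never take an integer value.

\begin{proposition}\label{prop:constraints}
At most four of the functions are moving. For every $k\neq0$, there is a class $b_k$ with $\chi(b_k)\neq0$ and $c_k(b_k)\leq\frac12$.
\end{proposition}
\begin{proof}
By Theorem \ref{thm:weight}, the subspace $\{c_k<1\}$ meets $\ker T$ trivially, so it has dimension at most two. Taking $k=1$ and $k=-1$, we see that at most two functions have $r(1)<1$, and at most two have $r(1)>1$. The second assertion follows from (S3), since $c_{-k}(\sigma)\geq2-\theta\geq\frac32$.
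\end{proof}

\subsection{Exclusion of type (I)}

Let $\|k\|$ be the largest distance from $k\tau$ to $\Z$, over all rotation numbers $\tau$.

\begin{lemma}\label{lem:continuity}
If $k\neq0$ and $\|k\|<\frac18$, then $b_k$ is invertible, and
\[
|c_{l+k}(b_k*a)-c_l(a)|\leq2\|k\|
\]
for all $l\in\Z$ and $a\neq0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:types}, every value of $c_{\pm k}$ is within $2\|k\|$ of an integer. Hence $c_{\pm k}(b_{\pm k})\leq2\|k\|$. By (S2), we get $c_0(b_k*b_{-k})<1$, so this product is a scalar by (S1). It is nonzero, because $\chi$ is multiplicative. The estimate now follows by applying (S2) to $b_k$ and to its inverse.
\end{proof}

\begin{proposition}\label{prop:noI}
No function has type \emph{(I)}.
\end{proposition}
\begin{proof}
Suppose that $r$ has type (I). Replacing $\varphi$ by its inverse if necessary, assume that $\varepsilon=0$. Fix $k>0$ with $\|k\|<\frac18$ and $s:=\{k\tau\}<\frac18$. Then $s=r(k)$ is a value of $c_k$.

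We claim that $1+s$ is also a value of $c_k$. Choose $l>0$ with $\|k+l\|\to0$. Then
\[
r(-l)=1+\{-l\tau\}\longrightarrow1+s.
\]
Lemma \ref{lem:continuity}, applied to $k+l$, shows that $r(-l)$ is within $2\|k+l\|$ of a value of $c_k$. Since $c_k$ has finitely many values, the claim follows.

Every class has the form $b_k*a$, and $|c_k(b_k*a)-c_0(a)|<\frac14$. The value $s$ must therefore be attained with $a$ a scalar, so $c_k(b_k)=s$. The value $1+s$ must be attained with $a=a_0+a_2$, where $a_0$ is a scalar and $a_2\in H^2(X;\F)$. But (S4) gives
\[
c_k(b_k*a)\leq\max\{c_k(b_k),c_k(b_k*a_2)\}<1+s,
\]
a contradiction.
\end{proof}

\subsection{Counting iterates}

Each rotation number defines a nontrivial character $\mathbb T\to\mathbb R/\Z$, which we denote by the same letter. To a function $r$ of type (II), associate the set
\[
S_r=\bigl\{g\in\mathbb T:\{\tau(g)\}+\{\tau'(g)\}\leq\tfrac12\bigr\}.
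\]
Its boundary has Haar measure zero.

\begin{lemma}\label{lem:measure}
The measure of $S_r$ is at most $\frac14$, with equality only if $\tau=\tau'$.
\end{lemma}
\begin{proof}
If the two characters are independent, the measure is $\frac18$. Otherwise $(\tau,\tau')$ maps $\mathbb T$ onto a circle $s\mapsto(as,bs)$. Here $a,b$ are coprime nonzero integers, and we may take $a+b>0$.

This circle is the locus $bu_1-au_2\in\Z$ in $(\mathbb R/\Z)^2$. So for generic $u\in(0,1)$, it meets the segment $u_1+u_2=u$, $u_i\geq0$, in $\lfloor au\rfloor+\lfloor bu\rfloor+1$ points. The function $\{as\}+\{bs\}$ has slope $a+b$. The measure of $S_r$ is therefore
\[
\frac1{a+b}\int_0^{1/2}\bigl(\lfloor au\rfloor+\lfloor bu\rfloor+1\bigr)\,du
=\frac18+\frac{e(a)+e(b)}{a+b},
\]
where $e(a)=1/(8a)$ for odd $a$, and $e(a)=0$ for even $a$.

If $a$ and $b$ are both odd, the last term is $1/(8ab)$. This is at most $\frac18$, with equality only for $a=b=1$. If, say, $b$ is even, the last term is $1/(8a(a+b))$. This is less than $\frac18$, since $b\neq0$.
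\end{proof}

\begin{thm}\label{thm:main}
Every Hamiltonian diffeomorphism of $X_d$, $d\leq4$, has infinitely many periodic points.
\end{thm}
\begin{proof}
Suppose not, and normalize $\varphi$ as in Section 3.2. By Propositions \ref{prop:constraints} and \ref{prop:noI}, there are at most four moving functions, all of type (II). For each $k>0$, one of them satisfies $r(k)\leq\frac12$. The positive multiples of the generator of $\mathbb T$ are equidistributed, so the sets $S_r$ cover $\mathbb T$ up to measure zero.

By Lemma \ref{lem:measure}, there are exactly four such sets, each has $\tau=\tau'$, and their pairwise intersections have measure zero. Choose $g\in\mathbb T$ close to $0$ at which none of the four characters $\tau$ vanishes. Two of the four small real numbers $\tau(g)$ have the same sign. Replacing $g$ by $-g$ if necessary, assume that both are positive. The corresponding two sets $S_r$ then contain a neighborhood of $g$, which is a contradiction.
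\end{proof}

\appendix

\section{Quantum cohomology with generic coefficients}

The degeneration below is Bayer's \cite{Bay}, who used it to prove semisimplicity. We need irreducibility as well.

\begin{proposition}\label{prop:field}
Let $Y_m$ be the blowup of $\mathbb P^2$ at $m\leq8$ general points, and let $\F$ be a field of characteristic different from $3$. The small quantum cohomology of $Y_m$ over the fraction field of $\F[H_2(Y_m;\Z)]$ is a field.
\end{proposition}
\begin{proof}
Let $\ell$ be the class of a line, and let $E_i$ be the exceptional classes. Give $e\ell-\sum a_iE_i$ the weight $Q^e\prod u_i^{a_i}$. Apart from the $E_i$, only classes with all $a_i\geq0$ contribute to the product. The invariants with $a_m=0$ are those of $Y_{m-1}$ \cite{GP}.

Use the basis $1,\ell,\pt,\epsilon_i=u_iE_i$. By the divisor axiom, a class other than $E_i$ contributes to the coefficient of $E_i$ only if $a_i\geq1$. The class $E_i$ contributes only the term $u_i^{-1}E_i$ of $E_i*E_i$. The structure constants thus lie in $\F[Q^{\pm1},u_1,\dots,u_m]$, and define a finite flat cover $Z_m$ of the spectrum of this ring.

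Modulo $u_i$, the element $\epsilon_i$ is an idempotent which annihilates the other basis elements except $1$. So over $\{u_i=0\}$, the cover is the disjoint union of one sheet and a copy of $Z_{m-1}$. Over $\{u_1=\dots=u_m=0\}$, it consists of $m$ sheets and the curve $\ell^3=Q$. It is \'etale near this locus. In particular its generic fibre is reduced, and its irreducible components are disjoint there.

We prove by induction that $Z_m$ is irreducible. This is clear for $m=0$. For $m=1$, Batyrev's presentation \cite{Bat} reduces the ring to the single relation $Q=s^3+u's^4$, where $u'$ is an invertible parameter. This is linear in $Q$, hence irreducible.

For $m\geq2$, the copy of $Z_{m-1}$ over $\{u_i=0\}$ lies in one component of $Z_m$. That component contains the curve $\ell^3=Q$, and all the sheets except possibly the $i$th. The components obtained for $i=1$ and $i=2$ share the curve, so they coincide and contain every sheet.
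\end{proof}

\end{document}
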